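\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\es}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\boldsymbol{n}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\title{Effective Neumann problems for arbitrary holes,\\ cracks and thin membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
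\maketitle

\begin{abstract}
We determine all strong limits of Neumann problems posed in varying open subsets of a bounded Lipschitz domain of $\R^d$, $d\ge3$. Nothing is assumed about the number, shape or position of the holes. A self-adjoint operator is such a limit if and only if its semigroup preserves positivity and mass and satisfies the Davies--Gaffney estimate with unit speed, and its bulk matrix obeys the upper Hashin--Shtrikman bound. When the volume of the holes vanishes, the last condition is empty, and the same class is generated by cracks or by thin layers of low mobility. This is a Neumann counterpart of the description of limits of Dirichlet problems by Dal Maso and Mosco. The proof runs the thin-membrane limit backwards: a given operator is assembled from a bulk phase, a dilute system of insulated wires, and membranes of prescribed permeability.
\end{abstract}

\section{Introduction}

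We study diffusion among impermeable obstacles of arbitrary shape. Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and let $\Omega_n$ be any sequence of open subsets of $\Omega$. For $f\in L^\infty(\Omega)$, let $u_n\in H^1(\Omega_n)$ be the variational solution of
\begin{equation}\label{npb}
\begin{cases}
u_n-\Delta u_n=f&\text{in }\Omega_n,\\
\nabla u_n\cdot\nn=0&\text{on }\partial\Omega_n.
\end{cases}
\end{equation}
These problems have a \emph{strong limit} if there are a volume fraction $\vt$ and, for every $f$, a bounded function $u$ such that
\begin{equation}\label{conv}
\one_{\Omega_n}\overset{*}{\rightharpoonup}\vt\ \text{ in }L^\infty(\Omega),
\qquad \int_{\Omega_n}|u_n-u|^2\longrightarrow0 .
\end{equation}
As we shall see, $u$ then solves an \emph{effective problem}
\begin{equation}\label{effpb}
u+Lu=f\quad\text{in }L^2(\Omega,\vt\,dx),
\end{equation}
where $L\ge0$ is self-adjoint. Our question is which pairs $(\vt,L)$ occur.

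\paragraph{Motivations and previous works.}
For Dirichlet conditions the answer has been known since 1987. Dal Maso and Mosco \cite{DM} showed that the limits are the operators $-\Delta+\mathfrak m$, where $\mathfrak m$ is any nonnegative Borel measure vanishing on sets of zero capacity. This result underlies the theory of relaxed shape optimization problems. To our knowledge no such description has been found for Neumann conditions; see \cite[Chapter~7]{BB} for the difficulties specific to this case.

The available results restrict the geometry. If functions extend across the holes with uniform bounds, the limit is an elliptic operator with a homogenized matrix \cite{CSJP,MK}. If the obstacles concentrate on a hypersurface $\Gamma$, as in the Neumann sieve \cite{Murat}, the energy acquires a transmission term $\int_\Gamma|u^+-u^-|^2d\mathfrak m$. Cortesani \cite{Cortesani} and Dal Maso, Franzina and Zucco \cite{DFZ} treated general obstacles of this kind, and the latter authors identified the measures $\mathfrak m$ that occur. In the plane there are stability theorems when the number of holes is bounded \cite{CD,BV}. Without such restrictions, bulk effects and interfaces can be mixed at all scales.

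Closest to our result is a theorem of Camar-Eddine and Seppecher \cite{CES}, which follows Mosco's work \cite{Mosco}. In dimension three, every Dirichlet form vanishing on constants is a limit of energies $\int\mu_n|\nabla u|^2$. Their construction uses fibres whose conductivity tends to infinity. In Problem~\eqref{npb} the conductivity is zero or one. Every connection then occupies volume, most Dirichlet forms are out of reach, and a sharp answer requires a construction that wastes no volume.

Our tool is the thin-membrane limit of Ciavolella, David and Poulain \cite{CDP}, who built on Sanchez-Palencia \cite{SP} to derive Kedem--Katchalsky conditions for a porous medium equation. A layer whose mobility is proportional to its thickness acts as an interface of prescribed permeability. The interface law is read off from a function that is affine across the layer, and no strong compactness is needed inside the layer. They use this to analyse one given membrane. We use it for synthesis, with a growing number of membranes that reproduce whatever part of $L$ is not bulk conduction. We also borrow from \cite{CES} the use of non-crossing wires in dimension three, and from \cite{ADH,MK} the scaling of weakly coupled periodic phases.

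\paragraph{Outline of the paper.}
Section~\ref{sec:hp} fixes the notation. In Section~\ref{sec:apriori} we derive the necessary conditions. We also show that they force the energy to split into conduction in space and exchange between different values above one point. Section~\ref{sec:limit} contains the construction. We approximate the split equation by a system with finitely many phases, in which almost all the flux is carried by a single bulk phase (Subsection~\ref{sub:phases}). We realize this system with membranes (Subsection~\ref{sub:membranes}), and finally replace all coefficients by holes (Subsection~\ref{sub:holes}). The outcome is the following theorem, in which $F$ denotes the closed quadratic form of $L$.

\begin{thm}[Characterization of the effective problems]\label{thm:main}
Let $d\ge3$, let $\vt:\Omega\to[0,1]$ be measurable and let $L\ge0$ be self-adjoint on $L^2(\Omega,\vt\,dx)$. Problem~\eqref{effpb} is a strong limit of Problems~\eqref{npb} if and only if the following three conditions hold. First,
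\begin{equation}\label{mass}\tag{A-mass}
e^{-tL}\text{ preserves positivity and }e^{-tL}1=1,\qquad t>0.
\end{equation}
Second, in the operator norm of $L^2(\Omega,\vt\,dx)$,
\begin{equation}\label{speed}\tag{A-speed}
\big\|e^{\xi\cdot x}\,e^{-tL}\,e^{-\xi\cdot x}\big\|\le e^{t|\xi|^2},\qquad t>0,\ \xi\in\R^d.
\end{equation}
These two conditions imply that $F(\varphi)=\int_\Omega A\nabla\varphi\cdot\nabla\varphi$ for $\varphi\in C^1(\R^d)$, with a unique symmetric matrix field $0\le A\le\vt I$. The third condition is
\begin{equation}\label{vol}\tag{A-vol}
\tr\,(I-A)^{-1}\le1+\frac{d-1}{1-\vt}\qquad\text{a.e. in }\{\vt<1\}.
\end{equation}
When they hold, each $\Omega_n$ can be taken to be $\Omega$ minus finitely many disjoint closed cubes.
\end{thm}

Smooth functions need not be a core for $F$, so $A$ does not determine $L$. For instance, $A=I$ for every transmission condition of the type recalled above. The theorem says that the volume fraction constrains only $A$. When no volume is lost, it takes a simpler form.

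\begin{cor}[Cracks and thin layers]\label{cor:main}
Let $d\ge3$ and let $L\ge0$ be self-adjoint on $L^2(\Omega)$. Then \eqref{mass} and \eqref{speed} together are equivalent to each of the following statements, where limits are strong resolvent limits and boundary conditions are of Neumann type.
\begin{itemize}
\item[(a)] $L$ is a limit of Laplacians in $\Omega\setminus K_n$, where $K_n$ is a finite union of closed $(d-1)$-dimensional cubes.
\item[(b)] $L$ is a limit of operators $-\dv(\mu_n\nabla)$, where $\inf\mu_n>0$, $\mu_n\le1$, and $\mu_n=1$ outside finitely many flat layers whose total volume tends to zero.
\item[(c)] $L$ is a limit of operators $-\dv(a_n\nabla)$ with symmetric elliptic matrices $a_n\le I$.
\end{itemize}
\end{cor}

Section~\ref{sec:end} lists the cases left open. The classical homogenization results we need are stated in Appendix~\ref{app}.

\section{Assumptions and notations}\label{sec:hp}

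Functions are real and $d\ge3$. For a measurable $m:\Omega\to[0,1]$ we write $L^2(m)=L^2(\Omega,m\,dx)$, and its elements are set to zero on $\{m=0\}$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\vt)$, and $\|\cdot\|_p$ refers to Lebesgue measure. Matrices carry the Euclidean norm, and $M_+$ is the positive part of a symmetric matrix $M$. A matrix field is \emph{elliptic} if it is measurable, symmetric, and lies between two positive multiples of $I$. Condition \eqref{speed} is a form of the Davies--Gaffney estimate \cite{Davies}.

\begin{definition}[Media and their convergence]
A \emph{medium} is a pair $(m,R)$, where $R$ is self-adjoint on $L^2(m)$, $0\le R\le1$, and $\|Rf\|_\infty\le\|f\|_\infty$. We say that $(m_n,R_n)\to(m,R)$ if
\[
m_n\overset{*}{\rightharpoonup}m,\qquad \int_\Omega m_n|R_nf-Rf|^2\to0\quad\text{for all }f\in L^\infty(\Omega).
\]
\end{definition}

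Problem~\eqref{npb} defines a medium with $m=\one_{\Omega_n}$. Under \eqref{conv}, the map $f\mapsto u$ inherits the properties of $R$ listed above, and \eqref{conv} is convergence of media. This convergence amounts to weak-$*$ convergence of $m_n$, $m_nR_nf$ and $m_n(R_nf)^2$. Since the operators are contractions, it suffices to test it on a countable set of bounded functions that is dense in $L^2(\Omega)$. It is therefore metrizable. Thus a limit of limits is a limit, and we may treat finitely many data $f$ at a time.

For an elliptic $a$ and a weight with $\inf m>0$, we denote by $[a,m]$ the medium in which $u=Rf$ solves $mu-\dv(a\nabla u)=mf$ in $\Omega$ with Neumann conditions. Finally, $\cK(\vt)$ is the set of symmetric matrices $0\le A\le\vt I$ that satisfy the inequality in \eqref{vol} if $\vt<1$.

\section{A priori estimates}\label{sec:apriori}

We start with a formula of Beurling--Deny type, see \cite{FOT}, written in the variables $(x,z)=(x,U(x))$. For $\phi\in C^1(\R^d\times\R^k)$, $l\ge0$ and a unit vector $e\in\R^k$, set
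\[
D\phi(x,z,l,e)=\int_0^1e\cdot\nabla_z\phi(x,z+sle)\,ds .
\]

\begin{lemma}[Structure of the energy]\label{lem:structure}
Assume \eqref{mass} and \eqref{speed}. There is a unique symmetric measurable $A$, with $0\le A\le\vt I$, that has the following property. Let $U:\Omega\to\R^k$ be bounded, with components in the domain of $F$. Then there are a $k\times d$ matrix field $P$ with $PAP^T\in L^1$, and a finite measure $\nu$ carried by $\{x\in\overline\Omega,\ |z|,|z+le|\le\|U\|_\infty\}$, such that for all $\phi,\psi\in C^1(\R^{d+k})$
\begin{equation}\label{structure}
F\big(\phi(\cdot,U),\psi(\cdot,U)\big)=\int_\Omega A\nabla^P\phi\cdot\nabla^P\psi\,dx+\int D\phi\,D\psi\,d\nu ,
\end{equation}
where $\nabla^P\phi=(\nabla_x\phi+P^T\nabla_z\phi)(x,U(x))$. Each row of $P$ depends only on the corresponding component of $U$.
\end{lemma}

\begin{proof}
By \eqref{mass} there is a symmetric positive measure $p_t$ on $\overline\Omega\times\overline\Omega$, with marginals $\vt\,dx$, such that $\langle v,e^{-tL}w\rangle=\int v(x)w(y)\,dp_t$. By the spectral theorem, $\frac1{2t}\int|v(y)-v(x)|^2dp_t$ increases to $F(v)\in[0,\infty]$ as $t\downarrow0$. Let $v\ge0$ be bounded with $F(v)<\infty$. Then
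\[
\int\cosh(\xi\cdot(y-x))\,v(x)v(y)\,dp_t\le e^{t|\xi|^2}\|v\|^2,\qquad
\int v(x)v(y)\,dp_t\ge\|v\|^2-tF(v).
\]
Subtract, divide by $t$ and let $t\to0$. Then replace $\xi$ by $s\xi$, divide by $s^2$ or by $s^4$, and let $s\to\infty$. Taking $v=1$ in the second case, we get
\begin{equation}\label{moments}
\limsup_{t\to0}\frac1{2t}\int(\xi\cdot(y-x))^2v(x)v(y)\,dp_t\le|\xi|^2\|v\|^2,\qquad
\lim_{t\to0}\frac1t\int|y-x|^4dp_t=0 .
\end{equation}
In particular the coordinates have finite energy, and so has $\phi(W)$, where $W(x)=(x,U(x))$.

Write $W(y)-W(x)=le$, with $l\ge0$ and $e=(e_x,e_z)$ a unit vector of $\R^{d+k}$. The images of $\frac1{2t}l^2p_t$ under $(x,y)\mapsto(w,l,e)$, $w=W(x)$, have bounded masses and supports. Let $\tilde\nu$ be a weak limit point. Then $F(\phi(W),\psi(W))=\int\tilde D\phi\,\tilde D\psi\,d\tilde\nu$, with $\tilde D\phi=\int_0^1e\cdot\nabla\phi(w+sle)\,ds$.

The second part of \eqref{moments} gives $\int l^2|e_x|^4d\tilde\nu=0$. Hence the part of $\tilde\nu$ on $\{l>0\}$ contributes a term of the second type in \eqref{structure}. The part on $\{l=0\}$ defines a nonnegative matrix-valued measure $\mathbf M(dw)=\int e\otimes e\,d\tilde\nu$. The first part of \eqref{moments}, with $v=\phi(W)$ and $\phi\ge0$, shows that its $xx$-block is at most $I\,W_\#(\vt\,dx)$. So the part of $\mathbf M$ that is singular with respect to $W_\#dx$ has only a $zz$-block. The density of the other part, composed with $W$, is a nonnegative matrix
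\[
\begin{pmatrix}A&\sigma^T\\ \sigma&B\end{pmatrix},\qquad 0\le A\le\vt I .
\]
Put $P=\sigma A^\dagger$, where $A^\dagger$ is the pseudo-inverse. Nonnegativity gives $\sigma=PA$ and $B\ge PAP^T$. Once the first term of \eqref{structure} is removed, what remains of $\mathbf M$ is a nonnegative $k\times k$ matrix-valued measure. We diagonalize it and include it in $\nu$, at $l=0$.

The values of $F$ on functions of $x$ alone determine $A$, as one sees from $\varphi(x)\cos(n\xi\cdot x)/n$ with $n\to\infty$. The identity $F(\varphi U_i,x_j)=\int U_i(A\nabla\varphi)_j+\int\varphi\,\sigma_{ij}$ then proves the last claim.
\end{proof}

\begin{lemma}[Necessary conditions]\label{lem:nec}
Under \eqref{conv}, the limit solves a problem \eqref{effpb} that satisfies \eqref{mass}, \eqref{speed} and \eqref{vol}.
\end{lemma}

\begin{proof}
Let $L_n$ be the Neumann Laplacian of $\Omega_n$, let $R_n=(1+L_n)^{-1}$, and let $(\vt,R)$ be the limit medium. Fix $\mu_0\in(0,1)$. Along a subsequence, $(\mu_0+(1-\mu_0)\one_{\Omega_n})I$ H-converges to some $B$. We have
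\[
\int_{\Omega_n}fR_nf=\max_w\int_{\Omega_n}\big(2fw-w^2-|\nabla w|^2\big).
\]
Inserting the recovery sequence of $\varphi\in C^1(\R^d)$ given by (H1) in the appendix, we find
\[
\langle f,Rf\rangle\ge2\langle f,\varphi\rangle-\|\varphi\|^2-\int_\Omega B\nabla\varphi\cdot\nabla\varphi ,
\]
first for bounded $f$ and then for all $f\in L^2(\vt)$. Thus $R$ is injective, and $L=R^{-1}-1\ge0$ is self-adjoint. Optimizing in $f$ gives $F(\varphi)\le\int B\nabla\varphi\cdot\nabla\varphi$.

The operators $L_n$ satisfy \eqref{mass}. They satisfy \eqref{speed} because $w=e^{-tL_n}f$ obeys
\begin{equation}\label{gaffney}
\frac12\frac d{dt}\int_{\Omega_n}e^{2\xi\cdot x}w^2=-\int_{\Omega_n}e^{2\xi\cdot x}\big(|\nabla w|^2+2w\,\xi\cdot\nabla w\big)\le|\xi|^2\int_{\Omega_n}e^{2\xi\cdot x}w^2 .
\end{equation}
For bounded $f,f'$ we have $\int_{\Omega_n}f'\,h(R_n)f\to\langle f',h(R)f\rangle$. This holds for polynomials $h$ by induction on the degree, and hence for all $h\in C([0,1])$. The choice $h(s)=e^{-t(1/s-1)}$ transfers both properties to $L$. Lemma~\ref{lem:structure} now applies and $A\le B$. The bound in (H2), with $\mu_0\to0$, gives \eqref{vol}.
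\end{proof}

The next lemma shows that solutions are almost affine at small scales wherever the medium conducts in all directions. The argument is in the spirit of Allard's constancy lemma \cite{Allard}.

\begin{lemma}[Flatness]\label{lem:flat}
In the setting of Lemma~\ref{lem:structure}, for almost every $x_0$ with $\det A(x_0)>0$,
\begin{equation}\label{flat}
\lim_{r\to0}\ \inf_{c\in\R^k}\ r^{-d}\int_{B_r(x_0)}\min\Big(1,\frac{|U(x)-c-P(x_0)x|}r\Big)dx=0 .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat one component $u$, with row $p$. Let $Y^n=n(n+L)^{-1}x$. Both $Y^n$ and $LY^n$ are bounded, and $F(Y^n_i-x_i)\to0$. Apply Lemma~\ref{lem:structure} to $(u,Y^n)$. It gives the row $p$, a $d\times d$ matrix $P^n$, and a measure $\nu^n$ whose directions we write as $e=(e^0,e')$. By \eqref{structure},
\[
\int_\Omega|(P^n-I)A^{1/2}|^2+\int|e'|^2d\nu^n\to0,\qquad\int|e^0|^2d\nu^n\le F(u).
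\]
Let $T^n=P^nA$, let $\gamma^n$ be the $x$-marginal of $|e^0||e'|\nu^n$, and let $\dot\gamma^n$ be the density of its absolutely continuous part. Along a subsequence, $T^n\to A$ and $\dot\gamma^n\to0$ almost everywhere. Let $x_0$ be such a point with $\det A(x_0)>0$. We may also assume, for every $n$, that $x_0$ is an $L^2$ Lebesgue point of $T^n$, a Lebesgue point of $T^np\in L^1$, and a point where $\gamma^n(B_r)/|B_r|\to\dot\gamma^n(x_0)$. Here $B_r=B_r(x_0)$.

Put $p_0=p(x_0)$. Let $c$ be a median of $u-p_0\cdot x$ on $B_r$, and set $b=\tanh((u-c-p_0\cdot x)/r)$. For $\Xi\in C^1_c(B_r)$, compute $F(\Xi b,Y^n)=\langle\Xi b,LY^n\rangle$ by \eqref{structure}. This gives
\[
\Big|\int b\,T^n\nabla\Xi\Big|\le\frac{\|\Xi\|_\infty}r\Big(r|B_r|\,\|LY^n\|_\infty+\int_{B_r}|T^n(p-p_0)|+\gamma^n(B_r)\Big).
\]
For large $n$ the matrices $T^n(x_0)$ have uniformly bounded inverses. So, as $r\to0$ with $n$ fixed,
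\[
r^{-d}\Big|\int b\,\nabla\Xi\Big|\le\big(C\dot\gamma^n(x_0)+o(1)\big)\frac{\|\Xi\|_\infty}r+o(1)\,r^{-d/2}\|\nabla\Xi\|_2 ,
\]
with $C$ independent of $n$. This inequality extends to $W^{1,2d}_0(B_r)$. Let $\bar b$ be the mean of $b$ on $B_r$. Bogovskii's theorem \cite[Section~III.3]{Galdi} gives $\Xi\in W_0^{1,2d}(B_r)^d$ with $\dv\Xi=b-\bar b$ and $\|\nabla\Xi\|_{2d}\le C\|b-\bar b\|_{L^{2d}(B_r)}$. Hence $\|\Xi\|_\infty\le Cr$ and $\|\nabla\Xi\|_2\le Cr^{d/2}$. Applying the inequality to the components of $\Xi$ yields
\[
\limsup_{r\to0}\ r^{-d}\int_{B_r}|b-\bar b|^2\le C\dot\gamma^n(x_0).
\]
The left side does not depend on $n$, so it vanishes. Since $0$ is a median of $b$, we also have $\bar b\to0$, and \eqref{flat} follows.
\end{proof}

\section{Limit $\es\to0$}\label{sec:limit}

From now on $L$ satisfies \eqref{mass} and \eqref{speed}, and $R=(1+L)^{-1}$. Fix $f\in L^\infty(\Omega)^k$, and set $U=Rf$ and $g=\vt(f-U)$. With $P$ and $\nu$ from Lemma~\ref{lem:structure}, let $\sigma=PA\in L^2$ and $S=PAP^T\in L^1$. Taking $\psi=z_1,\dots,z_k$ in \eqref{structure} gives the $\R^k$-valued identity
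\begin{equation}\label{lifted}
\int_\Omega\big(\sigma\nabla_x\phi+S\nabla_z\phi\big)(x,U)\,dx+\int D\phi\;e\,d\nu=\int_\Omega g\,\phi(x,U)\,dx .
\end{equation}
In the first two subsections, $C$ denotes constants that depend only on $d,k,\Omega,L$ and $f$.

\subsection{A system with finitely many phases}\label{sub:phases}

We approximate \eqref{lifted} by a system with three kinds of phases. There is one \emph{bulk} phase, indexed by $*$. There is a set $\cW$ of \emph{wires}, and the wire $\omega$ conducts only in one coordinate direction $i(\omega)$. There is a set $\cZ$ of \emph{nodes}, which do not conduct in space. A \emph{link} is an ordered pair $(\alpha,\beta)$ of distinct phases with $\beta\in\cZ$.

\begin{lemma}\label{lem:phases}
For every $\tau\in(0,1)$ there are $\lambda\in(0,\tau]$, a finite set $\cZ$, a set $\cW$ with the same number $N$ of wires in each direction, and the following objects:
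\begin{itemize}
\item for each phase, a function $v_\alpha\in C^\infty(\overline\Omega)^k$ with $|v_\alpha|\le C$;
\item open sets $O_*$ and $O_\omega$, with $\nabla v_\omega=0$ on $O_\omega$, and a symmetric field $\lambda I\le a_*\le I$ on $O_*$;
\item fluxes $j_*\in C_c^\infty(\Omega)^{k\times d}$ and $j_\omega\in C_c^\infty(\Omega)^k$, vanishing outside $O_*$ and $O_\omega$, with $\|j_*\|_2\le C$;
\item for each link, a flux $q_{\alpha\beta}\in L^\infty(\Omega)^k$ and a permeability $c_{\alpha\beta}\in L^\infty(\Omega)$ with $\inf c_{\alpha\beta}>0$.
\end{itemize}
For some $\tilde g$ and all $w_\alpha\in L^2(\Omega)$, they satisfy the balance law
\begin{equation}\label{balance}
-\int w_*\dv j_*-\sum_\omega\int w_\omega\,\partial_{i(\omega)}j_\omega+\sum_{(\alpha,\beta)}\int q_{\alpha\beta}(w_\alpha-w_\beta)=\int\tilde g\,w_* .
\end{equation}
Moreover,
\begin{gather}
\|\tilde g-g\|_2^2+\|v_*-U\|_2^2+\int_{O_*}|(a_*-A)_+|+\int_{O_*}\big|(j_*-\nabla v_*\,a_*)a_*^{-1/2}\big|^2\le C\tau,\label{estbulk}\\
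\frac N{\tau\lambda}\sum_\omega\int|j_\omega|^2\le C\tau,\qquad
\sum_{(\alpha,\beta)}\int\frac{|q_{\alpha\beta}-c_{\alpha\beta}(v_\alpha-v_\beta)|^2}{c_{\alpha\beta}}\le C\tau.\label{estlinks}
\end{gather}
\end{lemma}

The last inequality says that the Kedem--Katchalsky law holds approximately on the links.

\begin{proof}
\step{Step 1. Truncation.}
Let $\Pi(x)$ be the spectral projector of $A(x)$ on $[\lambda,1]$, and put
\[
P'=P\Pi,\qquad\sigma'=\sigma\Pi,\qquad S'=\sigma'P'^T,\qquad a'=A\Pi+\lambda(I-\Pi).
\]
Then $P'a'=\sigma'$ and $|\sigma-\sigma'|^2\le\lambda\tr(S-S')$. By dominated convergence, $S'\to S$ in $L^1$ as $\lambda\to0$. We can therefore choose first $\lambda\le\tau$, and then compact subsets $E_1\subset\{\Pi=I\}$ and $E_2\subset\{\Pi\ne I\}$ of $\Omega$, such that $E=E_1\cup E_2$ satisfies
\begin{equation}\label{choiceE}
|\Omega\setminus E|+\|S-S'\one_E\|_1+\frac1{\tau\lambda}\|\sigma-\sigma'\one_E\|_2^2\le\tau .
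\end{equation}
By the theorems of Lusin and Egorov, we may require that $A,\Pi,P$ be continuous on $E$ and that \eqref{flat} hold uniformly on $E_1$.

Constants $C'$ may also depend on $\lambda$ and $E$. Four more parameters $\delta,\kappa,r,1/n$ will be chosen small, in this order. We write $o(1)$ for quantities that vanish when $n\to\infty$ and then $r\to0$.

\step{Step 2. Regularization.}
Let $h=\kappa r$, and let $\zeta_h$ denote a standard mollifier of radius $h$, in $\R^d$ or in $\R^k$. Since $\Omega$ is Lipschitz, it has a smooth transversal vector field \cite{HMT}. So there is a smooth field $V$, vanishing near $E$, with $\overline{B_h(x+hV(x))}\subset\Omega$ for all $x\in\overline\Omega$ and small $h$. Set $K(x,y)=\zeta_h(y-x-hV(x))$ and
\[
[\varphi](y,z)=\int_\Omega\varphi(x)K(x,y)\,\zeta_h(z-U(x))\,dx,\qquad\rho=[1].
\]
These functions are smooth and compactly supported in $\Omega\times\R^k$. Both marginals of $K$ are at most $2$, and $\int\rho\,dz=1$ near $E$. By density of continuous functions,
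\begin{equation}\label{transl}
\iint_{\Omega\times\Omega}|\varphi(x)-\varphi(y)|^pK(x,y)=o(1)\qquad\text{for }\varphi\in L^p,\ p=1,2.
\end{equation}
In particular $\iint\rho(x,z)|z-U(x)|=o(1)$. Inserting $\phi^h(x,z)=\iint K(x,y)\zeta_h(z'-z)\phi(y,z')\,dy\,dz'$ in \eqref{lifted} gives, with $\sigma_h=\sigma(I+h\nabla V)^T$,
\begin{equation}\label{moll}
\iint\big([\sigma_h]\nabla_x\phi+[S]\nabla_z\phi\big)+\int D\phi^h\,e\,d\nu=\iint[g]\,\phi .
\end{equation}

\step{Step 3. The bulk phase.}
Let $\mathcal Q_1$ consist of the cubes of a grid of side $r$ that meet $E_1$. Let $\mathcal Q_2$ consist of the cubes of a grid of side $\kappa h$ that meet $E_2$. For small $r$, these cubes lie in $\Omega$ and do not overlap. For each cube $Q$, of side $r_Q$, pick $x_Q\in Q\cap E$. Let $P_Q,\sigma_Q,S_Q,a_Q$ be the values of $P',\sigma',S',a'$ at $x_Q$.

We claim that there are finitely many affine maps $u_{Q,i}$ with gradient $P_Q$, weights $p_{Q,i}>0$ of sum one, and a smooth probability density $\psi_Q$ supported in $\{|z|\le C'\kappa r_Q\}$, such that
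\begin{equation}\label{sheets}
\rho_Q(x,z)=\sum_ip_{Q,i}\,\psi_Q(z-u_{Q,i}(x))\quad\text{satisfies}\quad
\iint_{Q\times\R^k}|\rho-\rho_Q|\le(C'\kappa+o(1))|Q|
\end{equation}
uniformly in $Q$, with \emph{only one} map when $Q\in\mathcal Q_1$.

For $Q\in\mathcal Q_1$ we have $P_Q=P(x_Q)$. Take the affine map $u_Q$ given by \eqref{flat} on the ball of radius $2\sqrt d\,r$ about $x_Q$, and define $\rho_Q$ like $\rho$, with $u_Q$ in place of $U$. The claim follows from $\|\zeta_h(\cdot-z)-\zeta_h(\cdot-z')\|_1\le C\min(1,|z-z'|/h)$.

For $Q\in\mathcal Q_2$ we use $\int|\nabla\rho|\,dz\le C/h$. It shows that, for $x\in Q$, the function $\rho(x,\cdot)$ is within $C'\kappa$ of $\rho(x_Q,\cdot-P_Q(x-x_Q))$ in $L^1(\R^k)$. It remains to approximate $\rho(x_Q,\cdot)$ in $L^1$ by a convex combination of translates of a narrow mollifier, centred in its support. This proves the claim. In both cases $|u_{Q,i}|\le\|U\|_\infty+o(1)$ on $Q$.

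We now stack the maps $u_{Q,i}$ in parallel plates. Fix $\chi\in C_c^\infty((0,1)^d)$ with $0\le\chi\le1$ and $\int\chi\ge1-\delta$, and let $\chi_Q$ be its copy on $Q$. If $Q\in\mathcal Q_2$, there is a unit vector $\nn_Q$ with $\sigma_Q\nn_Q=0$. Choose smooth $1$-periodic functions $\R\to[0,1]$ with disjoint supports and means $(1-\delta)p_{Q,i}$, and let $b_{Q,i}(x)$ be their values at $n\,\nn_Q\cdot x$. If $Q\in\mathcal Q_1$, let $b_{Q,1}=1-\delta$. The functions $\chi_{Q,i}=\chi_Qb_{Q,i}$ have disjoint compact supports. Define
\[
O_*=\bigcup\{\chi_{Q,i}>0\},\qquad a_*=a_Q\text{ on }O_*\cap Q,\qquad j_*=\sum\chi_{Q,i}\,\sigma_Q .
\]
Let $v_*$ be smooth, bounded by $\|U\|_\infty+1$, and equal to $u_{Q,i}$ on the support of $\chi_{Q,i}$.

Next we subtract the flux of this phase from \eqref{moll}. Let $\bar\sigma=\sigma_Q$ and $\bar S=S_Q$ on $Q$, both being zero outside the cubes. Put
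\begin{gather*}
\bar\rho=(1-\delta)\sum_Q\chi_Q\rho_Q,\qquad \bar s=(1-\delta)\sum_Q\rho_Q\,\sigma_Q\nabla\chi_Q,\\
s_n=\sum_{Q,i}b_{Q,i}\,\psi_Q(z-u_{Q,i})\,\sigma_Q\nabla\chi_Q .
\end{gather*}
Since $\rho_Q$ depends only on $z-P_Qx$, integration by parts gives $\iint\bar\rho\,(\bar\sigma\nabla_x\phi+\bar S\nabla_z\phi)=-\iint\bar s\,\phi$. Since $\sigma_Q\nabla b_{Q,i}=0$, we have $\int s_n\,dz=\dv j_*$. Taking periodic primitives of $b_{Q,i}-(1-\delta)p_{Q,i}$ in the direction $\nn_Q$, we can write $\bar s-s_n=\dv_xJ'+s'$. Here $J'$ and $s'$ are smooth, uniformly $O(1/n)$, and supported in the support of $\bar\rho$. Therefore
\begin{equation}\label{rest}
\iint\big(J\nabla_x\phi+\Sigma\nabla_z\phi\big)+\int D\phi^h\,e\,d\nu=\iint q\,\phi,
\end{equation}
where
\[
J=[\sigma_h]-\bar\rho\bar\sigma+J',\qquad\Sigma=[S]-\bar\rho\bar S,\qquad q=[g]+s_n+s'.
\]
We set $\tilde g=\int q\,dz-\dv j_*$. Then $\tilde g=\int([g]+s')\,dz$, so $\|\tilde g-g\|_2=o(1)$.

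It remains to estimate these terms. Let $\hat\rho$ be the sum of $\rho$, $\bar\rho$ and the standard Gaussian density in $z$, so that $\int\hat\rho\,dz\le4$. As $r\to0$, we have $\bar\sigma\to\sigma'\one_E$ and $\bar S\to S'\one_E$ boundedly and almost everywhere. By the Cauchy--Schwarz inequality, \eqref{transl} and \eqref{choiceE},
\[
\iint\frac{|[\sigma_h]-\rho\bar\sigma|^2}{\hat\rho}\le\iint|\sigma_h(x)-\bar\sigma(y)|^2K(x,y)\le C\tau^2\lambda+o(1).
\]
Similarly, $\iint|[S]-\rho\bar S|\le C\tau+o(1)$. By \eqref{sheets}, the integral of $|\rho-\bar\rho|$ above the cubes is at most $C'(\delta+\kappa)+o(1)$. Hence
\begin{equation}\label{estJ}
\frac1{\tau\lambda}\iint\frac{|J|^2}{\hat\rho}+\iint|\Sigma|\le C\tau+\frac{C'}\tau(\delta+\kappa)+o(1).
\end{equation}

As $n\to\infty$, $b_{Q,i}$ converges weakly to its mean. So the integral of $1-\sum\chi_{Q,i}$ over the cubes is at most $C\delta+o(1)$. Since $P_Qa_Q=\sigma_Q$, the last term of \eqref{estbulk} is at most $C'\delta+o(1)$. The third term is at most $C\lambda+o(1)$. Moreover,
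\[
\int\sum\chi_{Q,i}|u_{Q,i}-U|\le\sum_Q\iint_{Q\times\R^k}\rho_Q\,|z-U(x)|+o(1)\le C'\kappa+o(1),
\]
so $\|v_*-U\|_1\le C\tau+C'(\delta+\kappa)+o(1)$. On the support of $s_n$ above $Q$ we have $|z-v_*(x)|\le C'\kappa r_Q$. Therefore
\begin{equation}\label{estq}
\iint|q|\,|z-v_*(x)|\le C\|v_*-U\|_1+C'\|\nabla\chi\|_\infty\,\kappa+o(1).
\end{equation}
We now fix $\delta,\kappa,r,n$ so that \eqref{estbulk} holds, $\|j_*\|_2\le\|\sigma\|_2+1$, and the left sides of \eqref{estJ} and \eqref{estq} are at most $C\tau$.

\step{Step 4. The nodes.}
In the last term on the left of \eqref{rest}, replace the length $l$ by $l+l_0$, with $l_0>0$. This translates the mollifier by at most $l_0$. The error is thus of the form $\iint\Sigma'\nabla_z\phi$, with $\Sigma'$ bounded and $\|\Sigma'\|_1\le Cl_0/h$. We choose $l_0=\tau h$ and absorb $\Sigma'$ into $\Sigma$. The modified term is an integral of difference quotients, namely
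\[
\int_\Omega\int\big(\phi(x,z^+)-\phi(x,z^-)\big)(z^+-z^-)\,\gamma_x(dz^+,dz^-)\,dx .
\]
The positive measures $\gamma_x$ have uniformly bounded masses, because $K$ is bounded and $l+l_0\ge l_0$. For small $r$, all terms are supported in the ball $\{|z|\le\|U\|_\infty+1\}$.

Let $(\pi_\beta)_{\beta\in\eta\Z^k}$ be a smooth partition of unity, with $\pi_\beta$ supported within $C\eta$ of $\beta$ and $|\nabla\pi_\beta|\le C/\eta$. Let $\cZ$ be the set of those $\beta$ for which the support of $\pi_\beta$ meets this ball, and put $v_\beta\equiv\beta$. For $\alpha,\beta\in\cZ$ define
\begin{gather*}
J_\beta=\int J\pi_\beta\,dz,\qquad\rho_\beta=\int\hat\rho\,\pi_\beta\,dz,\qquad q''_{*\beta}=\int q\,\pi_\beta\,dz,\qquad q''_{\alpha\beta}=\int\pi_\beta\,\Sigma\nabla\pi_\alpha\,dz,\\
q'_{\alpha\beta}=\int\pi_\alpha(z^+)\pi_\beta(z^-)(z^+-z^-)\,d\gamma_x,\qquad c'_{\alpha\beta}=\int\pi_\alpha(z^+)\pi_\beta(z^-)\,d\gamma_x .
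\end{gather*}
Take $\phi=\sum w_\beta(x)\pi_\beta(z)$ in \eqref{rest}, with smooth $w_\beta$, and use the definition of $\tilde g$. We obtain
\begin{multline}\label{nodes}
-\int w_*\dv j_*+\sum_\beta\int J_\beta\nabla w_\beta+\sum_{\alpha,\beta\in\cZ}\int(q'_{\alpha\beta}+q''_{\alpha\beta})(w_\alpha-w_\beta)\\
+\sum_\beta\int q''_{*\beta}(w_*-w_\beta)=\int\tilde g\,w_* .
\end{multline}
We have $|q'_{\alpha\beta}-c'_{\alpha\beta}(\alpha-\beta)|\le C\eta\,c'_{\alpha\beta}$, and $q''_{\alpha\beta}=0$ unless $|\alpha-\beta|\le C\eta$. So for small $\eta$, the bounds \eqref{estJ} and \eqref{estq} give, with $0/0=0$,
\begin{equation}\label{estnodes}
\begin{gathered}
\sum_\beta\int\frac{|J_\beta|^2}{\rho_\beta}\le C\tau^2\lambda,\\
\sum_{(\alpha,\beta)}\int\Big(\frac{|q'_{\alpha\beta}-c'_{\alpha\beta}(v_\alpha-v_\beta)|^2}{c'_{\alpha\beta}}+|q''_{\alpha\beta}|\,|v_\alpha-v_\beta|\Big)\le C\tau .
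\end{gathered}
\end{equation}
Here and below, $q'_{\alpha\beta}=0$ and $c'_{\alpha\beta}=0$ when $\alpha$ is not a node.

\step{Step 5. The wires.}
The functions $\rho_\beta$ are uniformly continuous and bounded away from zero, and $\sum\rho_\beta\le4$. Take a smooth partition of unity $(\varphi_B)$ on $\overline\Omega$, subordinate to finitely many open cubes $B$ so small that $\sup_B\rho_\beta\le2\inf_B\rho_\beta$. We choose the cubes so that they split into $3^d$ classes, with disjoint closures within each class. For each class and each direction we reserve $N'$ wires, so $N=3^dN'$.

Over the cube $B$, and in each direction, we assign $N_{B\beta}=\lfloor N'\inf_B\rho_\beta/4\rfloor$ wires of the class of $B$ to the node $\beta$. There are enough wires for this, and $N_{B\beta}\ge N'\rho_\beta/16$ on $B$ if $N'$ is large. If $\omega$ is assigned to $\beta$ over $B$, we set on $B$
\[
v_\omega=\beta,\qquad j_\omega=\frac{\varphi_B\,J_\beta\,e_{i(\omega)}}{N_{B\beta}},\qquad q''_{\omega\beta}=\partial_{i(\omega)}j_\omega ,
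\]
where $e_i$ are the coordinate vectors. Elsewhere $j_\omega$ and $q''_{\omega\beta}$ are zero, and $v_\omega$ is extended smoothly with the same bound. Let $O_\omega$ be the union of the cubes over which $\omega$ is assigned. Integrating by parts,
\[
\sum_\beta\int J_\beta\nabla w_\beta=-\sum_\omega\int w_\omega\partial_{i(\omega)}j_\omega+\sum_{\omega,\beta}\int q''_{\omega\beta}(w_\omega-w_\beta).
\]
Thus \eqref{nodes} becomes \eqref{balance}, with $q_{\alpha\beta}=q'_{\alpha\beta}+q''_{\alpha\beta}$, and it extends to $L^2$ by density. The first bound in \eqref{estlinks} follows from $N\sum|j_\omega|^2\le16\cdot3^d\sum|J_\beta|^2/\rho_\beta$. The new links add nothing to \eqref{estnodes}, since $v_\omega=v_\beta$ wherever $q''_{\omega\beta}\ne0$.

\step{Step 6. The permeabilities.}
On a given link write $\Delta=v_\alpha-v_\beta$, and set $c=c'+c''$ with $c''=(|q''|+\iota)/(|\Delta|+\iota)$ and $\iota>0$. The function $(q,c)\mapsto|q-c\Delta|^2/c$ is subadditive, so
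\[
\frac{|q'+q''-c\Delta|^2}c\le\frac{|q'-c'\Delta|^2}{c'}+4(|q''|+\iota)(|\Delta|+\iota).
\]
For small $\iota$, \eqref{estnodes} gives the second bound in \eqref{estlinks}.
\end{proof}

\subsection{Membranes, test functions and passage to the limit}\label{sub:membranes}

We now place all the phases in one periodicity cell and join them by membranes.

\begin{thm}\label{thm:aniso}
The medium $(\vt,R)$ is a limit of media $[a_n,m_n]$ such that
\[
a_n\le I,\qquad a_n\le A+s_nI,\qquad m_n=\min(1,\vt+2s_n),
\]
for some functions $s_n$ with $\inf s_n>0$ and $\|s_n\|_1\to0$.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:phases} with $\tau$ small, and define $\ell<1/4$ by $\ell^{d-1}=\tau\lambda$.

\step{Step 1. The cell.}
Identify the torus with $[-\frac12,\frac12]^d$, and let $\varrho(y)$ be the second largest of the numbers $|y_i|$. The bulk phase occupies the connected set $Y_*=\{\varrho>\ell\}$. Everything else is placed in the cross $H=\{\varrho<\ell\}$, whose volume is at most $C\tau\lambda$.

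Take disjoint closed intervals $I_1,\dots,I_d\subset(-\ell,\ell)$ of length $\ell/d$. The $d$ prisms $\{y_j\in I_i\text{ for all }j\ne i\}$ are disjoint, because $d\ge3$. In the $i$-th prism we place $N$ parallel open prisms $Y_\omega$ with disjoint closures, one for each wire of direction $i$, with $|Y_\omega|\ge\tau\lambda/(CN)$. Removing their closures leaves $H$ connected.

For each link we place in the remaining space a small open box $T_{\alpha\beta}$, the \emph{membrane}. These boxes have disjoint closures. Each has thickness $t$ and two opposite faces of area $s$, assigned to $\alpha$ and to $\beta$. If $\alpha$ is the bulk or a wire, its face lies on a flat part of $\partial Y_\alpha$. For each node $\beta$ we join all the faces assigned to $\beta$ by a polygonal tree. Since $d\ge3$, the trees can be chosen disjoint. We thicken them into connected open polyhedra $Y_\beta$, each of which covers its faces from outside the boxes. This is done so that all the $Y_\alpha$ have disjoint closures, and meet the closed membranes only along their own faces. Let $\nn_{\alpha\beta}$ be the unit normal to $T_{\alpha\beta}$ pointing from $\beta$ to $\alpha$.

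We also need to divert the bulk flux around $H$. Let $\psi$ be Lipschitz, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and put
\[
\Phi_i(y)=y_i\,\psi\big(\max(|y_i|,\varrho(y))/\ell\big),\qquad X=\cof\nabla\Phi .
\]
The map $\Phi-y$ is periodic and vanishes on $\{\varrho\ge2\ell\}$, and $|\nabla\Phi|\le C$. On $H$ the rank of $\nabla\Phi$ is at most one. Hence the rows of $X$ are divergence free, and
\begin{equation}\label{X}
X=0\text{ on }H,\qquad\int X\,dy=I,\qquad\int|X-I|^2dy\le C\tau\lambda .
\end{equation}

\step{Step 2. Mobility, test function and flux.}
With $y=x/\es$, define
\[
a_\es(x)=\begin{cases}
a_*(x)&\text{if }y\in Y_*,\ x\in O_*,\\
I&\text{if }y\in Y_\omega,\ x\in O_\omega,\\
\es I&\text{at the other points where }y\in\bigcup Y_\alpha,\\
\es^2\,(t/s)\,c_{\alpha\beta}(x)\,I&\text{if }y\in T_{\alpha\beta},\\
\es^3I&\text{elsewhere}.
\end{cases}
\]
In a membrane, the ratio of mobility to thickness is $\es c_{\alpha\beta}/s$, and the area per unit volume is $s/\es$. For small $\es$ we have $a_\es\le I$ and $\|(a_\es-A)_+\|_1\le C\tau$.

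As in \cite{CDP}, we interpolate affinely across the membranes. Let $(\phi_\alpha)$ be a Lipschitz map from the torus to the simplex $\{\phi_\alpha\ge0,\ \sum\phi_\alpha=1\}$, equal to the vertex $\alpha$ on $Y_\alpha$ and affine on each $T_{\alpha\beta}$. It is obtained by Lipschitz extension followed by projection on the simplex. Set
\begin{align*}
v_\es&=\sum_\alpha v_\alpha(x)\,\phi_\alpha(y),\\
j_\es&=j_*(x)X(y)+\sum_\omega\frac{\one_{Y_\omega}(y)}{|Y_\omega|}\,j_\omega(x)\otimes e_{i(\omega)}+\frac\es s\sum_{(\alpha,\beta)}\one_{T_{\alpha\beta}}(y)\,q_{\alpha\beta}(x)\otimes\nn_{\alpha\beta}.
\end{align*}
We claim that
\begin{equation}\label{defect}
\limsup_{\es\to0}\Big(\|v_\es-U\|_2^2+\int_\Omega\big|(j_\es-\nabla v_\es\,a_\es)a_\es^{-1/2}\big|^2\Big)\le C\tau .
\end{equation}
The first term is controlled by \eqref{estbulk}, since $v_\es$ is bounded by $C$ and equals $v_*$ when $y\in Y_*$. For the second term we examine the five regions in the definition of $a_\es$. The first contributes at most $C\tau+2\lambda^{-1}\|j_*\|_2^2\int|X-I|^2\le C\tau$. The second contributes $\sum\|j_\omega\|_2^2/|Y_\omega|\le C\tau$. In the third and fifth, $j_\es=0$ and the contribution is $O(\es)$. In a membrane, $\nabla v_\es=(\es t)^{-1}(v_\alpha-v_\beta)\otimes\nn_{\alpha\beta}+O(1)$, so
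\[
j_\es-\nabla v_\es\,a_\es=\frac\es s\big(q_{\alpha\beta}-c_{\alpha\beta}(v_\alpha-v_\beta)\big)\otimes\nn_{\alpha\beta}+O(\es^2).
\]
Since $|T_{\alpha\beta}|=st$, the contribution of the membranes tends to the second sum in \eqref{estlinks}. This proves \eqref{defect}.

\step{Step 3. Passage to the limit.}
Let $w_\es\in H^1(\Omega)$ satisfy $\int a_\es\nabla w_\es\cdot\nabla w_\es+w_\es^2\le1$. Along a subsequence, $w_\es$ two-scale converges \cite{A92} to some $w(x,y)$ of $L^2$ norm at most one. Let $G$ be the interior of the union of all the closures of the $Y_\alpha$ and $T_{\alpha\beta}$. The field $\es\one_G(x/\es)\nabla w_\es$ is bounded in $L^2$, and it tends to zero strongly on the sets $\{x/\es\in Y_\alpha\}$. Testing with fields compactly supported in $\Omega\times G$ shows that its two-scale limit is $\nabla_yw$ there. Consequently,
\[
w(x,y)=w_\alpha(x)\quad\text{for }y\in Y_\alpha,\qquad
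\int_{T_{\alpha\beta}}\nn_{\alpha\beta}\cdot\nabla_yw\,dy=s\,(w_\alpha-w_\beta).
\]
In $\int j_\es\nabla w_\es$ we integrate the first two terms of $j_\es$ by parts. Their periodic factors are divergence free, so \eqref{X} shows that $\int j_\es\nabla w_\es$ converges to the left side of \eqref{balance}, that is, to $\int\tilde g\,w_*$. On the other hand, $\int g\,w_\es\to\iint g\,w$. These two limits differ by at most $C(\|\tilde g-g\|_2+|H|^{1/2})\le C\tau^{1/2}$.

The sequence $w_\es$ was arbitrary. Together with \eqref{defect}, this shows that for small $\es$ the pair $a=a_\es$, $v=v_\es$ satisfies
\begin{equation}\label{almost}
\Big|\int_\Omega\nabla v\,a\nabla w-\int_\Omega g\,w\Big|\le C\tau^{1/2}\Big(\int_\Omega a\nabla w\cdot\nabla w+w^2\Big)^{1/2}\quad\text{for all }w\in H^1(\Omega).
\end{equation}

\step{Step 4. The weight.}
Let $s_\tau=\tau^{1/2}+|(a-A)_+|$ and $m=\min(1,\vt+2s_\tau)$. Then $m\ge\tau^{1/2}$ and $\|m-\vt\|_1\le2\|s_\tau\|_1\le C\tau^{1/2}$. Let $u$ be the solution in $[a,m]$ with datum $f_i$, and let $w=v_i-u$. Recalling that $g=\vt(f-U)$, we have
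\[
\int a\nabla w\cdot\nabla w+mw^2=\int\big(a\nabla v_i\cdot\nabla w-g_iw\big)+\int m(v_i-U_i)w+\int(m-\vt)(U_i-f_i)w .
\]
By \eqref{almost}, \eqref{defect} and $0\le m-\vt\le m$, the right side is at most $C\tau^{1/4}$ times the square root of the left side. Hence $\int m|u-U_i|^2\le C\tau^{1/2}$. Since $\tau$ and the finite family $f$ are arbitrary, the theorem follows.
\end{proof}

\subsection{Thin layers and holes}\label{sub:holes}

A second use of thin layers allows us to lower any mobility matrix at no cost in volume.

\begin{lemma}\label{lem:layers}
Let $a\le b\le I$ be elliptic and let $\inf m>0$. Let $\Theta$ be a Borel function on $(0,1]$ with $\mu\le\Theta(\mu)\le1$. Then $[a,m]$ is a limit of media $[a_\es,m_\es]$ of the following form. Outside finitely many flat layers, whose total volume tends to zero, $(a_\es,m_\es)=(b,m)$. In the layers, $(a_\es,m_\es)=(\mu_\es I,\Theta(\mu_\es))$ with $\mu_\es\le1$.
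\end{lemma}

\begin{proof}
By bounded almost everywhere approximation of $a^{-1}-b^{-1}\ge0$ and (H1), we may assume that
\[
a^{-1}=b^{-1}+\sum_ir_i(x)\,\nn_i\otimes\nn_i ,
\]
with finitely many pairwise non-parallel unit vectors $\nn_i$ and positive $r_i\in C^\infty(\overline\Omega)$. Let $\beta$ be continuous and $1$-periodic, with $\beta(0)=0$, $\beta'=1$ on $(0,\es)$ and $\beta'=-\es/(1-\es)$ on $(\es,1)$. Put $\beta_i(x)=\es\beta(\nn_i\cdot x/\es)$, so that $|\beta_i|\le\es^2$. The $i$-th family of layers is $\Lambda_i=\{x\in\Omega:\nabla\beta_i=\nn_i\}$. We have $|\Lambda_i|=O(\es)$, and $|\Lambda_i\cap\Lambda_{i'}|=O(\es^2)$ for $i\ne i'$. In the layers we set $\mu_\es=\es/\sum_ir_i\one_{\Lambda_i}$.

Given $v\in C^\infty(\overline\Omega)$ and $j\in C_c^\infty(\Omega)^d$, define
\[
v_\es=v+\es^{-1}\sum_ir_i\,(j\cdot\nn_i)\,\beta_i,\qquad\Psi=x-\sum_i\beta_i\nn_i,\qquad j_\es=(\cof\nabla\Psi)^T\,j\circ\Psi .
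\]
For small $\es$, the field $j_\es$ has compact support in $\Omega$, and $\dv j_\es=\det\nabla\Psi\,(\dv j)\circ\Psi$. Let $u_\es$ be the solution in $[a_\es,m_\es]$ with bounded datum $f$. Testing its equation with $v_\es-u_\es$ gives the Prager--Synge type bound
\begin{equation}\label{PS}
\int m_\es|v_\es-u_\es|^2\le\int\big|a_\es^{-1/2}(j_\es-a_\es\nabla v_\es)\big|^2+\int\frac{|m_\es(v_\es-f)-\dv j_\es|^2}{m_\es}.
\end{equation}
Outside the layers, $b^{-1}j_\es-\nabla v_\es=a^{-1}j-\nabla v+O(\es)$ and $\dv j_\es=\dv j+O(\es)$. At points that lie in exactly one $\Lambda_i$, we have $\nabla\Psi=I-\nn_i\otimes\nn_i+O(\es)$. There, both $j_\es$ and $\mu_\es\nabla v_\es$ equal $(j\cdot\nn_i)\nn_i+O(\es)$, and $\dv j_\es=O(\es)$. Since $1/m_\es\le1/\mu_\es=O(1/\es)$, both integrands on the right of \eqref{PS} are bounded at these points. On the intersections of layers they are $O(1/\es)$. The layers therefore contribute $O(\es)$, and
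\[
\limsup_{\es\to0}\int m_\es|v-u_\es|^2\le\|a^{-1}j-\nabla v\|_2^2+\int\frac{|m(v-f)-\dv j|^2}m .
\]
Let $u$ be the solution in $[a,m]$. Since $\Omega$ is Lipschitz and $a\nabla u$ has zero normal trace, we can let $v\to u$ in $H^1$ and $j\to a\nabla u$ in $H(\dv)$. The right side then tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Lemma~\ref{lem:nec}. Let $\mathcal N$ be the closure of the set of Neumann problems in $\Omega$ minus finitely many disjoint closed cubes. We must show that $(\vt,R)\in\mathcal N$.

\step{Step 1. The bound is preserved.}
Let $(a,m,s)$ be one of the triples in Theorem~\ref{thm:aniso}. At a point where $m<1$, we have $a\le(\vt+s)I\le mI$, and \eqref{vol} gives
\[
\tr(I-a)^{-1}\le\tr(I-A)^{-1}+\frac{ds}{(1-\vt)(1-m)}\le1+\frac{d-1}{1-m},
\]
because $ds\le(d-1)(m-\vt)$. So $a\in\cK(m)$ almost everywhere. It suffices to prove that every such medium $[a,m]$ belongs to $\mathcal N$.

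\step{Step 2. Realization.}
On $\{m<1\}$, put $M_0=m^{-1}\big(I-(1-m)(I-a)^{-1}\big)$. The condition $a\in\cK(m)$ gives $M_0\ge0$ and $\tr M_0\ge1$. Let $M=M_0/\tr M_0$ there, and $M=I/d$ elsewhere. For $\mu_0\in(0,1)$, let $b$ be given by \eqref{laminate}. Since $M\le M_0$ on $\{m<1\}$, we have $a\le b\le I$.

Take $\Theta$ from (H3) and set $m'=m+(1-m)\Theta(\mu_0)$. By Lemma~\ref{lem:layers}, $[a,m']$ is a limit of media with coefficients $(b,m')$ outside layers and $(\mu I,\Theta(\mu))$ inside them. By (H2) and (H1), each of these is a limit of media $[\mu I,\Theta(\mu)]$, where $\mu\in\{\mu_0,1\}$ outside the layers. These belong to $\mathcal N$ by (H3). Thus $[a,m']\in\mathcal N$. Letting $\mu_0\to0$ gives $[a,m]\in\mathcal N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The operators in (a), (b) and (c) satisfy \eqref{mass}, and they satisfy \eqref{speed} by the computation \eqref{gaffney}. Both properties pass to strong resolvent limits. Conversely, for $\vt=1$, Theorem~\ref{thm:aniso} gives (c), and then Lemma~\ref{lem:layers} with $b=I$ and $\Theta=1$ gives (b). Theorem~\ref{thm:main} provides cubic holes whose total volume tends to zero. Let $K_n$ be their boundary. The solution is unchanged outside the holes and bounded by $\|f\|_\infty$ inside them, which proves (a).
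\end{proof}

\begin{remark}
For fixed $\vt$, the set of limit energies $F$ is convex. Indeed, \eqref{mass} and \eqref{speed} pass to convex combinations of forms by the Trotter--Kato product formula \cite{Kato}. Moreover $A$ depends linearly on $F$, and $\cK(\vt)$ is convex.
\end{remark}

\begin{remark}
Let $\vt=1$. For small $c>0$, the energy $c\iint|u(x)-u(y)|^2dx\,dy$ satisfies \eqref{mass} and lies below the Dirichlet integral. By Lemma~\ref{lem:structure} it is not a limit.

On the other hand, for any finite measure $\mathfrak m\ge dx$ on $\Omega$, consider $F(u)=\int|dDu/d\mathfrak m|^2d\mathfrak m$ on the functions $u\in BV\cap L^2$ with $Du\ll\mathfrak m$ and finite energy. This form is closed and Markovian, and $F(e^{\xi\cdot x}u,e^{-\xi\cdot x}u)\ge-|\xi|^2\|u\|^2$. As in \eqref{gaffney}, this gives \eqref{speed}, so $F$ is a limit of cracks. A surface part of $\mathfrak m$ gives a Kedem--Katchalsky interface, and other singular parts give membranes spread over fractal sets.
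\end{remark}

\section{Conclusions and perspectives}\label{sec:end}

In dimension three or more, the strong limits of Neumann problems are described by three conditions: conservation of positivity and mass, unit speed, and a pointwise bound on the bulk matrix. Thin membranes are enough to produce every other feature of the limit.

Two questions are not answered here. The first is the planar case. The conditions remain necessary there, but our wires and nodes would have to cross. The second concerns sequences with no strongly convergent subsequence, such as double-porosity media, whose limits involve several fields at each point. Lemma~\ref{lem:flat} is then unavailable. A sharp description would require optimal joint bounds on the conductivities of several interpenetrating networks.

\appendix
\section{Classical homogenization results}\label{app}

\noindent\textbf{(H1)} See \cite[Chapter~1]{A02}. A sequence of symmetric matrix fields $a_n$ with common ellipticity bounds has an H-convergent subsequence. H-convergence is local, and it follows from convergence almost everywhere. Suppose that $a_n$ H-converges to $a$. Then each $\varphi\in H^1(\Omega)$ is the $L^2$ limit of functions $\varphi_n$ with $\int a_n\nabla\varphi_n\cdot\nabla\varphi_n\to\int a\nabla\varphi\cdot\nabla\varphi$, and solutions of Neumann problems converge weakly in $H^1$. By Rellich's theorem, $[a_n,m_n]\to[a,m]$ whenever $m_n\overset{*}{\rightharpoonup}m$ with a common positive lower bound.

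\medskip
\noindent\textbf{(H2)} This is part of the theorem of Murat--Tartar and Lurie--Cherkaev; see \cite{Tartar} and \cite[Chapter~2]{A02}. Let $\mu_0\in(0,1)$. Suppose that characteristic functions $\chi_n$ converge weakly-$*$ to $m$, and that $(\mu_0+(1-\mu_0)\chi_n)I$ H-converges to $b$. Then, almost everywhere on $\{m<1\}$,
\[
b<I,\qquad(1-m)\tr(I-b)^{-1}\le\frac d{1-\mu_0}-m .
\]
Conversely, such a sequence $\chi_n$ exists for every measurable $m:\Omega\to[0,1]$ and
\begin{equation}\label{laminate}
b=I-(1-m)\Big(\frac1{1-\mu_0}I-mM\Big)^{-1},
\end{equation}
where $M\ge0$ is any measurable symmetric field with $\tr M=1$.

\medskip
\noindent\textbf{(H3)} For $t\in[0,1)$, let $Y_t$ be the unit cell with a concentric cubic hole of side $t$, and let $\mathsf k(t)=\min\int_{Y_t}|e_1+\nabla w|^2$ over periodic $w$. Let $t(x)$ be constant on each of finitely many cubes of a grid, compactly contained in $\Omega$, and zero elsewhere. Perforate each cube periodically with the cell $Y_t$. As the period tends to zero, the Neumann problems converge to $[\mathsf k(t)I,1-t^d]$. This is the theorem of \cite{CSJP}, whose extension operator and identification of the limit are local.

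We use the following consequence. The test function $w=0$ and the lines that avoid the hole give $1-t^{d-1}\le\mathsf k(t)\le1-t^d$. Piecewise affine changes of variables show that $\mathsf k$ is continuous. For $\mu\in(0,1]$, let $t(\mu)$ be the smallest solution of $\mathsf k(t)=\mu$, and put $\Theta(\mu)=1-t(\mu)^d$. Then $\Theta$ is monotone, $\mu\le\Theta(\mu)\le1$, and $\Theta(\mu)\to0$ as $\mu\to0$. Let $\mu(x)\le1$ be measurable with $\inf\mu>0$. Approximating $t(\mu(x))$ almost everywhere by step functions and using (H1), we see that $[\mu I,\Theta(\mu)]$ is a limit of Neumann problems with finitely many cubic holes.

\begin{thebibliography}{99}
\bibitem{A92} G.~Allaire. Homogenization and two-scale convergence. \emph{SIAM J. Math. Anal.} 23, 1992.
\bibitem{A02} G.~Allaire. \emph{Shape Optimization by the Homogenization Method}. Springer, 2002.
\bibitem{Allard} W.~K. Allard. An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled. \emph{Proc. Sympos. Pure Math.} 44, 1986.
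\bibitem{ADH} T.~Arbogast, J.~Douglas and U.~Hornung. Derivation of the double porosity model of single phase flow via homogenization theory. \emph{SIAM J. Math. Anal.} 21, 1990.
\bibitem{BB} D.~Bucur and G.~Buttazzo. \emph{Variational Methods in Shape Optimization Problems}. Birkh\"auser, 2005.
\bibitem{BV} D.~Bucur and N.~Varchon. Boundary variation for a Neumann problem. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 29, 2000.
\bibitem{CES} M.~Camar-Eddine and P.~Seppecher. Closure of the set of diffusion functionals with respect to the Mosco-convergence. \emph{Math. Models Methods Appl. Sci.} 12, 2002.
\bibitem{CD} A.~Chambolle and F.~Doveri. Continuity of Neumann linear elliptic problems on varying two-dimensional bounded open sets. \emph{Comm. Partial Differential Equations} 22, 1997.
\bibitem{CDP} G.~Ciavolella, N.~David and A.~Poulain. Effective interface conditions for a porous medium type problem. arXiv:2105.02063.
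\bibitem{CSJP} D.~Cioranescu and J.~Saint Jean Paulin. Homogenization in open sets with holes. \emph{J. Math. Anal. Appl.} 71, 1979.
\bibitem{Cortesani} G.~Cortesani. Asymptotic behaviour of a sequence of Neumann problems. \emph{Comm. Partial Differential Equations} 22, 1997.
\bibitem{DFZ} G.~Dal Maso, G.~Franzina and D.~Zucco. Transmission conditions obtained by homogenisation. \emph{Nonlinear Anal.} 177, 2018.
\bibitem{DM} G.~Dal Maso and U.~Mosco. Wiener's criterion and $\Gamma$-convergence. \emph{Appl. Math. Optim.} 15, 1987.
\bibitem{Davies} E.~B. Davies. Heat kernel bounds, conservation of probability and the Feller property. \emph{J. Anal. Math.} 58, 1992.
\bibitem{FOT} M.~Fukushima, Y.~Oshima and M.~Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. De Gruyter, 2nd edition, 2011.
\bibitem{Galdi} G.~P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Springer, 2nd edition, 2011.
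\bibitem{HMT} S.~Hofmann, M.~Mitrea and M.~Taylor. Geometric and transformational properties of Lipschitz domains, Semmes--Kenig--Toro domains, and other classes of finite perimeter domains. \emph{J. Geom. Anal.} 17, 2007.
\bibitem{Kato} T.~Kato. Trotter's product formula for an arbitrary pair of self-adjoint contraction semigroups. In \emph{Topics in Functional Analysis}, Academic Press, 1978.
\bibitem{MK} V.~A. Marchenko and E.~Ya. Khruslov. \emph{Homogenization of Partial Differential Equations}. Birkh\"auser, 2006.
\bibitem{Mosco} U.~Mosco. Composite media and asymptotic Dirichlet forms. \emph{J. Funct. Anal.} 123, 1994.
\bibitem{Murat} F.~Murat. The Neumann sieve. In \emph{Nonlinear Variational Problems}, Pitman, 1985.
\bibitem{SP} E.~Sanchez-Palencia. Probl\`emes de perturbations li\'es aux ph\'enom\`enes de conduction \`a travers des couches minces de grande r\'esistivit\'e. \emph{J. Math. Pures Appl.} 53, 1974.
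\bibitem{Tartar} L.~Tartar. Estimations fines des coefficients homog\'en\'eis\'es. In \emph{Ennio De Giorgi Colloquium}, Pitman, 1985.
\end{thebibliography}

\end{document}
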